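\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\MI}{\mathbf I}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}

\title[H\"older densities and curves through Cantor dusts]
{H\"older densities of self-similar measures and the dimension of
curves through Cantor dusts}
\author{Claude}
\date{Autonomous unpublished manuscript}

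\begin{document}

\begin{abstract}
We prove that an exponentially separated homogeneous self-similar measure
on the line, with all weights smaller than the contraction ratio, has a
H\"older continuous density if and only if its Fourier transform has power
decay. Hence Bernoulli convolutions have H\"older densities for all
$\lambda\in(1/2,1)$ outside a set of Hausdorff dimension zero, and the
projections of a Cantor dust of dimension $s>1$ contain intervals outside
a zero-dimensional set of directions. We deduce that every curve with
nonvanishing curvature meets such a dust in dimension either $0$ or $s-1$.
For $x^\alpha+y^\alpha=1$ in the $\lambda$-Cantor set, with $\alpha$
irrational, the expected dimension formula holds for every $\lambda>1/4$.
The main tool is an entropy inequality comparing dependent with
independent digits.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

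If a circle meets $C_\lambda\times C_\lambda$ in a set of positive
Hausdorff dimension, must that dimension be
\[
d(\lambda):=\frac{2\log2}{\log(1/\lambda)}-1\,?
\]
Here $C_\lambda=\{(1-\lambda)\sum_{i\geq0}\varepsilon_i\lambda^i:
\varepsilon_i\in\{0,1\}\}$ is the $\lambda$-Cantor set.

Under magnification a curve turns into lines, so this is a question about
sections of the dust by lines. Curvature allows us to discard a
zero-dimensional set of slopes. The intercepts are dictated by the curve,
and none of them can be discarded. We must therefore understand the
projections of the dust at \emph{every} point, in all directions outside a
set of dimension zero.

Yu~\cite{Yu} studied missing-digit points on curved manifolds when the
missing-digit set is sufficiently large. Jiang, Kong, Li and
Wang~\cite{JKLW} conjectured the value $d(1/3)$ for the unit circle and the
middle-third set, and Li, Shen and Wu~\cite{LSW} obtained positive
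dimension for $\lambda>\sqrt2-1$. Our starting point is the work of Jiang,
Li and Xi~\cite{JLX} on
\[
E_{\alpha,\lambda}:=\{(x,y)\in C_\lambda\times C_\lambda:
x^\alpha+y^\alpha=1\},\qquad\alpha>1 .
\]
They showed that its dimension is zero for $\lambda\leq1/4$, and positive
for $\lambda=1/3$ and for $\lambda\geq(\sqrt3-1)/2$. For irrational
$\alpha$ they obtained the value $d(\lambda)$ for almost every
$\lambda\in(\sqrt3/4,1/2)$. They left open the dimension at prescribed
parameters and the intermediate part of the phase diagram.

Behind this lies an older problem, the pointwise regularity of
self-similar measures with overlaps. Solomyak~\cite{So} proved that almost
every Bernoulli convolution with $\lambda\in(1/2,1)$ has an $L^2$ density.
Building on Hochman~\cite{Ho}, Shmerkin~\cite{Sh14,Sh19} obtained a density
in every $L^q$, $q<\infty$, outside a zero-dimensional set of parameters.
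Splitting the series in two then gives continuity, but only for
$\lambda>2^{-1/2}$. Recently Cheng, Fang, Ma and Zhang~\cite{CFMZ} obtained
all finite $q$ for rational $\lambda$, and Kittle and Kogler~\cite{KK2}
obtained continuity for explicit algebraic parameters near $1$. For planar
self-similar sets of dimension greater than one, Shmerkin and
Solomyak~\cite{SS} proved that projections have positive length outside a
zero-dimensional set of directions. Whether they contain intervals is an
affine form of a conjecture of Palis, whose nonlinear form was proved by
Moreira and Yoccoz~\cite{MY}.

\subsection{Main Results}

We address two questions.
\begin{itemize}
\item (Q1) When does a self-similar measure with overlaps have a H\"older
continuous density?
\item (Q2) Which dimensions can occur when a prescribed curve meets a
Cantor dust, and where does each occur in the family $E_{\alpha,\lambda}$?
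\end{itemize}

Let $0<\lambda<1$, let $\cA\subset\mathbb R$ be finite, and let $p$ be a
positive probability vector on $\cA$. For a finite or infinite word $w$ put
$\pi w=\sum_{i\geq0}w_i\lambda^i$, and let $\nu$ be the image of
$p^{\otimes\mathbb N}$ under $\pi$. We call the system \emph{exponentially
separated} if, for some integer $R$,
\begin{equation}\label{eq:ES}
|\pi w-\pi\tilde w|\geq\lambda^{Rn}\qquad
\text{for all $n\geq1$ and all distinct }w,\tilde w\in\cA^n .
\end{equation}
We say that $\nu$ has \emph{power Fourier decay} if
$|\widehat\nu(\xi)|=O(|\xi|^{-\kappa})$ for some $\kappa>0$.
Section~\ref{sec:holder} answers (Q1) as follows.

\begin{theorem}\label{thm:criterion}
Suppose that \eqref{eq:ES} holds and $\max p<\lambda$. Then $\nu$ has a
H\"older continuous density on $\mathbb R$ if and only if it has power
Fourier decay.
\end{theorem}

If $\max p>\lambda$ there is no bounded density, and Lebesgue measure on
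$[0,1]$ shows that equality cannot be allowed.

\begin{corollary}\label{cor:BC}
For all $\lambda\in(1/2,1)$ outside a set of Hausdorff dimension zero, the
law of $\sum_{i\geq0}\pm\lambda^i$, with fair independent signs, has a
H\"older continuous density.
\end{corollary}

By a \emph{Cantor dust} we mean the attractor $K$ of finitely many maps
$z\mapsto\lambda z+a$, $a\in\cD\subset\mathbb R^2$, under which the images
of $K$ are disjoint. Put $N=\#\cD$ and $s=\log N/\log(1/\lambda)=\dimH K$.
Let $\mu$ be the self-similar measure on $K$ with equal weights, and let
$P_r(x,y)=y-rx$. The next two theorems are proved in
Section~\ref{sec:curves}.

\begin{theorem}\label{thm:lines}
Let $K$ be a Cantor dust with $s>1$. There is a set $\cE\subset\mathbb R$
with $\dimH\cE=0$ such that, for $r\notin\cE$, the measure $P_r\mu$ has a
H\"older continuous density $f_r$. In particular $P_rK$ is the closure of
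its interior. Moreover, for every $u\in\mathbb R$, the section
$K\cap P_r^{-1}(u)$ has positive and finite $\mathcal H^{s-1}$-measure if
$f_r(u)>0$, and has dimension zero if $f_r(u)=0$.
\end{theorem}

Thus for every $\lambda>1/4$ the sum $C_\lambda+rC_\lambda$ contains an
interval for all $r$ outside a set of dimension zero. For curves there are
no exceptions.

\begin{theorem}\label{thm:curves}
Let $K$ be a Cantor dust with $s>1$, and let $\Gamma$ be a $C^2$ curve
with nonvanishing curvature. Then $\dimH(K\cap\Gamma)\in\{0,s-1\}$.
\end{theorem}

Section~\ref{sec:diagram} locates the two phases for
$x^\alpha+y^\alpha=1$.

\begin{theorem}\label{thm:diagram}
For $\alpha>1$ and $1/4<\lambda<1/2$ the following hold.
\begin{enumerate}
\item The dimension of $E_{\alpha,\lambda}$ is $0$ or $d(\lambda)$, and the
pairs $(\alpha,\lambda)$ for which it is $d(\lambda)$ form an open set.
\item If $\alpha$ is irrational, then $\dimH E_{\alpha,\lambda}=d(\lambda)$
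for every $\lambda\in(1/4,1/2)$.
\item If $\Lambda\subset(1/4,1/2)$ is compact, then only finitely many
$\alpha>1$ satisfy $\dimH E_{\alpha,\lambda}=0$ for some
$\lambda\in\Lambda$.
\end{enumerate}
\end{theorem}

Combining this with the results of~\cite{JLX} quoted above gives three
consequences. For irrational $\alpha$ there is exactly one phase
transition, at $\lambda=1/4$. For each $\varepsilon>0$, only finitely many
exponents have their last transition beyond $1/4+\varepsilon$. Finally,
$\dimH E_{\alpha,1/3}=2\log2/\log3-1$ for all $\alpha>1$, which for
$\alpha=2$ is the value conjectured in~\cite{JKLW}. The last two
consequences use computer-assisted theorems of~\cite{JLX}. None of our
numbered statements depends on them.

The difficulty in Theorem~\ref{thm:criterion} is to pass from an $L^2$
estimate to an estimate at an arbitrary point $x$. For this we condition
the digits on the event that their sum is close to $x$, which destroys
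their independence. Section~\ref{sec:compare} proves an inequality which
shows that the conditioned sum is nevertheless spread over finer scales as
widely as for a typical $x$, unless the event is unusually improbable.

\section{Comparing dependent and independent digits}\label{sec:compare}

This section shows that noise which looks independent on short blocks,
even given its remote past, erases no more information than independent
noise. Self-similarity plays no role here.

We write $H$ for Shannon entropy and $\MI$ for mutual information.
Positions in a word of length $n$ are $0,\dots,n-1$. An
\emph{$\ell$-block} is an interval $[i\ell,(i+1)\ell)$ contained in
$[0,n)$. For a block $I$, the parts of $w$ in, before and after $I$ are
$w_I$, $w_{<I}$ and $w_{>I}$. Random words come in sequences with lengths
$n\to\infty$, and we suppress the index.

\begin{definition}
Let $w\in\cA^n$ be random and let $j$ divide $L$. For a $j$-block $I$
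contained in an $L$-block $B$, let $\tau_I$ be the expected total variation
distance between $p^{\otimes j}$ and the conditional law of $w_I$ given
$w_{<B}$. We call $w$ \emph{locally Bernoulli} if, for every $j$,
\[
\lim_{L\to\infty,\ j\mid L}\ \limsup_{n\to\infty}\ \frac jn\sum_I\tau_I=0 .
\]
\end{definition}

Such a word may have much smaller entropy than $nH(p)$.

\begin{theorem}\label{thm:compare}
Fix finite sets $\mathcal V,\mathcal Y$ and a map
$\phi:\mathcal V\times\cA\to\mathcal Y$. Let $w$ be locally Bernoulli, let
$w'$ have law $p^{\otimes n}$, and let $v\in\mathcal V^n$ and $\mathcal S$
be arbitrary random variables. Suppose that $w$, $w'$ and $(v,\mathcal S)$
are independent. Put $z_i=\phi(v_i,w_i)$ and $y_i=\phi(v_i,w_i')$. Then
\[
\MI(v;z\mid\mathcal S)\geq\MI(v;y\mid\mathcal S)-o(n).
\]
\end{theorem}

We replace $y$ by $z$ one block at a time. The total loss does not depend
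on the block length. We show that a positive loss would force a bounded
quantity to grow indefinitely with the block length. The telescoping
resembles the sum identity of Csisz\'ar and K\"orner~\cite{CK}, and the
choice of scale is an entropy pigeonhole argument, as in~\cite{Tao}.

\begin{proof}
All entropies are conditional on $\mathcal S$, and $C$ denotes constants
depending only on the alphabets. Fix an integer $m$. Choose successively
lengths $\ell_0,\dots,\ell_{m^2}$, each dividing the next, with
$\ell_0\geq m$, such that for each pair $(j,L)=(\ell_b,\ell_{b+1})$ we have
$\frac jn\sum_I\tau_I\leq1/m$ for large $n$. Discarding boundedly many
letters, we may assume that $\ell_{m^2}$ divides $n$. With sums over the
$\ell_a$-blocks $J$, put
\[
Y_a=\frac1n\sum_J\MI(v;y_J\mid z_{<J},y_{>J}),\qquad
Z_a=\frac1n\sum_J\MI(v;z_J\mid z_{<J},y_{>J}).
\]
Then $0\leq Y_a\leq C$. Telescoping $\MI(v;z_{<t},y_{\geq t})$ over the
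endpoints $t$ of these blocks gives, for every $a$,
\begin{equation}\label{eq:telescope}
Y_a-Z_a=\Delta:=\frac{\MI(v;y)-\MI(v;z)}n .
\end{equation}
We claim that for each $a\geq m$ there is $b\in[a-m,a)$ with
\begin{equation}\label{eq:claim}
Z_a\geq Y_b-C/m .
\end{equation}
Together with \eqref{eq:telescope} this gives $Y_a\geq Y_b+\Delta-C/m$.
Starting from $a=m^2$, we can apply this inequality $m$ times. Thus
$m(\Delta-C/m)\leq C$ for large $n$, and the theorem follows because $m$
is arbitrary.

\emph{Choice of $b$.} For $b\leq a$ put
\[
F_b=\frac1n\sum_IH(v_I,w_I\mid z_{<I},y_{>J})\in[0,C],
\]
where $I$ runs over the $\ell_b$-blocks and $J$ is the $\ell_a$-block
containing $I$. Let $b<a$, let $B$ be the $\ell_{b+1}$-block containing
$I$, and let $B'$ be the part of $B$ before $I$. Since $v_{B'},w_{B'}$
determine $z_{B'}$, the chain rule gives
\[
F_b-F_{b+1}=\frac1n\sum_Ie_I,\qquad
e_I:=\MI(v_I,w_I\,;\,v_{B'},w_{B'}\mid z_{<I},y_{>J})\geq0 .
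\]
Hence we can fix $b\in[a-m,a)$ with $\sum_Ie_I\leq Cn/m$.

\emph{Passing to short blocks.} Put $\mathcal G_I=(z_{<B},y_{>J},v_{B'})$.
Two applications of the chain rule give
\begin{equation}\label{eq:step1}
nZ_a=\sum_B\MI(v;z_B\mid z_{<B},y_{>J})
\geq\sum_B\MI(v_B;z_B\mid z_{<B},y_{>J})
\geq\sum_I\MI(v_I;z_I\mid\mathcal G_I).
\end{equation}

\emph{Replacing the noise.} Both $v_I$ and $\mathcal G_I$ are functions of
$\Omega=(w_{<B},v,\mathcal S,w'_{>J})$. The law of $w_I$ given $\Omega$ is
its law given $w_{<B}$. So there is a word $\tilde w_I$ of law
$p^{\otimes\ell_b}$, independent of $\Omega$, with
$\PP(\tilde w_I\neq w_I)=\tau_I$. Let $\tilde y_I$ be obtained from $v_I$
and $\tilde w_I$ by applying $\phi$. Then $(\Omega,\tilde y_I)$ and
$(\Omega,y_I)$ have the same law. By Fano's inequality,
\begin{equation}\label{eq:step2}
\MI(v_I;y_I\mid\mathcal G_I)-\MI(v_I;z_I\mid\mathcal G_I)
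\leq H(\tilde y_I\mid z_I)\leq C(1+\ell_b\tau_I).
\end{equation}
The sum of these errors over $I$ is at most $Cn/m$.

\emph{Restoring the conditioning.} The word $y_I$ is a function of $v_I$
and $w'_I$, and $w'_I$ is independent of $(v,\mathcal S,w,w'_{>I})$.
Therefore
\begin{align*}
\MI(v_I;y_I\mid\mathcal G_I)
&=H(y_I\mid\mathcal G_I)-H(y_I\mid v_I)\\
&\geq H(y_I\mid z_{<I},y_{>J},v_{B'},w_{B'})-H(y_I\mid v_I)\\
&\geq H(y_I\mid z_{<I},y_{>J})-e_I-H(y_I\mid v_I)\\
&\geq H(y_I\mid z_{<I},y_{>I})-e_I-H(y_I\mid v_I)
=\MI(v;y_I\mid z_{<I},y_{>I})-e_I .
\end{align*}
The first and third inequalities add conditioning, and the second is data
processing. Summing over $I$ and using \eqref{eq:step1} and
\eqref{eq:step2} proves \eqref{eq:claim}.
\end{proof}

For a finitely valued real random variable $X$ and $r>0$, we use the
averaged entropy at scale $r$ from \cite[Section~2.2]{Va},
\[
H(X;r)=\int_0^1H(\lfloor X/r+\theta\rfloor)\,d\theta=\MI(X;X+rU),
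\]
where $U$ is independent of $X$ and uniform on $[0,1]$.

\begin{corollary}\label{cor:compare}
Let $w$ be locally Bernoulli and let $w'$ have law $p^{\otimes n}$. For any
scales $r=r_n>0$,
\[
H(\pi w;r)\geq H(\pi w';r)-H(w')+H(w)-o(n).
\]
\end{corollary}

\begin{proof}
Identify the letters with the standard basis of $\mathbb Z^{\cA}$ and
extend $\pi$ additively to $(\mathbb Z^{\cA})^n$. Fix an integer $q$. Let
the $v_i$ be independent and uniform on $\{1,\dots,q\}^{\cA}$, with
$v,U,w,w'$ independent. Apply Theorem~\ref{thm:compare} with
\[
z=v+w,\qquad y=v+w',\qquad\mathcal S=\pi v-rU .
\]
It gives $H(v\mid z,\mathcal S)\leq H(v\mid y,\mathcal S)+o(n)$. Given $z$,
the words $v$ and $w$ determine each other, and
$\pi z-\mathcal S=\pi w+rU$. The same holds for $y$ and $w'$. Hence
\[
H(w\mid z,\pi w+rU)\leq H(w'\mid y,\pi w'+rU)+o(n)
\leq H(w'\mid\pi w'+rU)+o(n).
\]
Removing $z$ from the conditioning on the left adds
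\[
\MI(w;z\mid\pi w+rU)\leq H(z)-H(v)\leq n\,\#\cA\,\log(1+1/q).
\]
As $q$ is arbitrary, $H(w\mid\pi w+rU)\leq H(w'\mid\pi w'+rU)+o(n)$. This
is the assertion, because $H(\pi w;r)=H(w)-H(w\mid\pi w+rU)$.
\end{proof}

\section{H\"older densities}\label{sec:holder}

We first prove a non-concentration estimate for finite sums below their
natural scale, and then combine it with an $L^2$ estimate to obtain
Theorem~\ref{thm:criterion}.

Assume \eqref{eq:ES} and $\max p<\lambda$. After an affine change of
variable, $\cA\subset[0,1-\lambda]$, so every sum $\pi w$ lies in $[0,1]$.
From now on entropies use logarithms to base $1/\lambda$; thus $H(p)>1$.
Let $S_n=\pi w'$, where $w'$ has law $p^{\otimes n}$.

We use the following case of Shmerkin's theorem
\cite[Theorem~6.2 and Lemma~1.7]{Sh19}. If a homogeneous self-similar
measure $\rho$ is exponentially separated and no weight exceeds its
contraction ratio, then
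\begin{equation}\label{eq:frostman}
\rho(V)\leq C_\delta|V|^{1-\delta}\qquad
\text{for every interval $V$ and every }\delta>0 .
\end{equation}
Fix an integer $m\geq2$ with $(\max p)^{m-1}\leq\lambda^m$. For $j\geq1$
and $0\leq b<m$, let $\nu_{j,b}$ be the law of the series defining $\nu$
after deleting the positions $i$ with $\lfloor i/j\rfloor\equiv b\pmod m$.
This measure is self-similar with ratio $\lambda^{mj}$ and weights at most
$\lambda^{mj}$, and it inherits exponential separation. So
\eqref{eq:frostman} holds for $\nu$ and for every $\nu_{j,b}$.

\subsection{Finite sums below their natural scale}

\begin{lemma}\label{lem:fibre}
Let $w\in\cA^n$ be random. Suppose that $\pi w$ is confined to a
deterministic interval of length $O(\lambda^n)$, and that
$\PP(w=\omega)\leq\lambda^{-n-o(n)}p^{\otimes n}(\omega)$ uniformly in
$\omega$. Then $w$ is locally Bernoulli and $H(w)\geq nH(p)-n-o(n)$.
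\end{lemma}

\begin{proof}
Fix $j$ and $\delta>0$, and let $L$ be a large multiple of $j$. For an
$L$-block $B$, let $Q_B$ be the law of $w_B$ given $w_{<B}$, and let $Q_I$
be its marginals on the $j$-blocks $I\subset B$. Number these blocks from
zero and divide them into classes modulo $m$.

Given $w_{<B}$, the number $\pi(w_B)$ is confined to an interval of length
$O(\lambda^L)$. Fix also the letters in the blocks of class $b$. By
\eqref{eq:frostman} for $\nu_{j,b}$, the other letters of $w_B$ are then
confined to a set of product measure at most $\lambda^{(1-2\delta)L}$. The
chain rule for relative entropy, and its superadditivity with respect to a
product measure, give
\[
D(Q_B\,\|\,p^{\otimes L})\geq(1-2\delta)L
+\sum_{I\subset B\text{ of class }b}D(Q_I\,\|\,p^{\otimes j}).
\]
The expectations of the left sides add up to at most the relative entropy
of $w$ with respect to $p^{\otimes n}$, which is at most $n+o(n)$. Summing
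over $B$, and then over $b$, yields
\[
\frac jn\sum_I\EE\,D(Q_I\,\|\,p^{\otimes j})\leq2mj\delta+o(1).
\]
Pinsker's inequality shows that $w$ is locally Bernoulli. The case $j=1$
gives $-\EE\log p^{\otimes n}(w)=nH(p)+o(n)$, and the bound for $H(w)$
follows from the hypothesis.
\end{proof}

The next lemma concerns independent digits. Its proof is an instance of
the variance summation method; compare \cite{Ho,Va,KK1}.

\begin{lemma}\label{lem:typical}
For every $\varepsilon>0$ there is an integer $M$ such that, for all large
$k$ and all $t\in[Mk,2Mk]$,
\[
H(S_t;\lambda^{t+k})\geq t+(1-\varepsilon)k .
\]
\end{lemma}

\begin{proof}
Write $H(X;r|2r)=H(X;r)-H(X;2r)$. For a randomly translated grid of mesh
$2r$, this is the conditional entropy of the half-cell containing $X$ given
the cell. It lies in $[0,\log2]$, is translation invariant, and is concave
in the law of $X$.

\emph{Two-point components.} Put $c=(H(p)-1)/2$, and increase $R$ so that
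$R>1+c$. By \eqref{eq:ES} we have $H(S_l;\lambda^{Rl})=(1+2c)l$, whereas
$H(S_l;\lambda^{(1+c)l})\leq(1+c)l+O(1)$. So for large $l$ there is
$r\in[\lambda^{Rl},\lambda^{(1+c)l}]$ with $H(S_l;r|2r)\geq c_1$, where
$c_1>0$ is independent of $l$.

From the law of $S_l$ repeatedly remove the largest possible multiple of a
uniform measure on two atoms whose distance lies in $[\delta r,2r]$, until
no such pair remains. Let $\beta$ be the mass removed. A cell contributes
to the conditional entropy of the remainder only if all its remaining
atoms are within $\delta r$ of its midpoint. For a given atom this has
probability at most $\delta$. Hence
$c_1\leq H(\beta,1-\beta)+(\beta+\delta)\log2$. With $\delta$ fixed and
small, we get $\beta\geq c_2>0$. Thus there is an integer
$u_l\in[(1+c)l,Rl]$ such that a proportion $c_2$ of the law of $S_l$ is a
mixture of uniform two-point measures with gaps comparable to
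$\lambda^{u_l}$.

\emph{Summation at one scale.} Fix an integer $Q\geq R/c$ and a large
integer $W$. Put $l_a=Q^ak$ for $1\leq a\leq W$, and $M=RQ^W$. Let
$u\in[t,t+k]$ be an integer. The intervals of positions
\[
[u-u_{l_a},\,u-u_{l_a}+l_a)\subset[u-Rl_a,\,u-cl_a)
\]
are disjoint and lie in $[0,t)$. The $a$-th contributes an independent copy
of $\lambda^{u-u_{l_a}}S_{l_a}$ to $S_t$. Apart from a mass tending to zero
as $W\to\infty$, the law of $S_t$ is therefore a mixture of translates of
sums of between $c_2W/2$ and $W$ independent symmetric two-point variables,
with gaps comparable to $\lambda^u$.

Divide such a sum by $\sqrt W\lambda^u$. By the Berry--Esseen theorem, its
distribution function is within $O(W^{-1/2})$ of that of a Gaussian whose
variance lies in a fixed compact subset of $(0,\infty)$. For these
Gaussians $H(\,\cdot\,;r|2r)\to\log2$ uniformly as $r\to0$. Choose $r_0$
small, and then $W$ large. Concavity gives
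$H(S_t;r|2r)\geq(1-\varepsilon/2)\log2$ whenever
$r/(r_0\sqrt W)\in[\lambda^{u+1},\lambda^u]$. Letting $u$ vary and summing
over dyadic scales, we obtain
\[
H(S_t;\lambda^{t+k})-H(S_t;\lambda^t)
\geq(1-\varepsilon/2)k-O_\varepsilon(1).
\]
Finally, $H(S_t;\lambda^t)\geq t-o(t)$ by \eqref{eq:frostman}, and
$t\leq2Mk$.
\end{proof}

\begin{proposition}\label{prop:thin}
For every $\varepsilon>0$ there are an integer $M$ and $\delta>0$ with the
following property. Let $k$ be large and $t\in[Mk,2Mk]$. If
$E\subset\mathbb R$ has diameter at most $2\lambda^t$ and is covered by at
most $\lambda^{-(1-\varepsilon)k}$ intervals of length $\lambda^{t+k}$,
then
\[
\PP(S_t\in E)\leq\lambda^{(1+\delta)t}.
\]
\end{proposition}

\begin{proof}
Take $M$ from Lemma~\ref{lem:typical} for $\varepsilon/2$. If no $\delta$
works, there is a sequence of admissible triples $(k,t,E)$ with
$k\to\infty$ and $\PP(S_t\in E)\geq\lambda^{t+o(t)}$. Let $w\in\cA^t$ have
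the law $p^{\otimes t}$ conditioned on $\pi w\in E$. Lemma~\ref{lem:fibre}
applies to $w$, so Corollary~\ref{cor:compare} and Lemma~\ref{lem:typical}
give
\[
H(\pi w;\lambda^{t+k})\geq H(S_t;\lambda^{t+k})-t-o(t)
\geq(1-\varepsilon/2)k-o(k).
\]
The covering of $E$ bounds the left side by $(1-\varepsilon)k+O(1)$, a
contradiction.
\end{proof}

\subsection{From Fourier decay to pointwise regularity}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
A compactly supported H\"older function has power Fourier decay. For the
converse, suppose that $|\widehat\nu(\xi)|=O(|\xi|^{-\kappa})$.

\emph{A Sobolev estimate.} We use the splitting idea of~\cite{Sh14}.
Grouping the positions modulo $m$ writes $\widehat\nu$ as a product of $m$
factors. At each $\xi$ one of them is $O(|\xi|^{-\kappa/m})$, so
\[
|\widehat\nu(\xi)|^2\leq C|\xi|^{-2\kappa/m}
\sum_{b<m}|\widehat{\nu_{1,b}}(\xi)|^2 .
\]
By \eqref{eq:frostman}, each $\nu_{1,b}$ has finite $(1-\delta)$-energy,
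that is, $\int|\widehat{\nu_{1,b}}(\xi)|^2|\xi|^{-\delta}d\xi<\infty$, for
every $\delta\in(0,1)$. Hence
$\int|\widehat\nu(\xi)|^2|\xi|^{2\sigma}d\xi<\infty$ for some
$\sigma\in(0,1)$.

Let $\varphi$ be a smooth probability density supported in $[0,1]$. Put
$\varphi_n(x)=\lambda^{-n}\varphi(\lambda^{-n}x)$ and
$\psi_n=\nu*(\varphi_{n+1}-\varphi_n)$. Then $\psi_n$ is supported in
$[0,2]$. Since $|\widehat\varphi_{k+1}(\xi)-\widehat\varphi_k(\xi)|
\leq C|\lambda^k\xi|^\sigma$, the Sobolev estimate and \eqref{eq:frostman}
give
\[
\|\psi_k\|_2\leq C\lambda^{\sigma k},\qquad
\|\psi_k\|_\infty\leq\lambda^{-o(k)},\qquad
\|\psi_k'\|_\infty\leq\lambda^{-k-o(k)} .
\]

\emph{The set of large values.} Let
$G_k=\{|\psi_k|\geq\lambda^{\sigma k/3}\}$. By the derivative bound, the
interval of length $\lambda^k$ centred at any point of $G_k$ contributes at
least $\lambda^{k+\sigma k+o(k)}$ to $\|\psi_k\|_2^2$. A
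$\lambda^k$-separated subset of $G_k$ thus has at most
$\lambda^{-(1-\sigma)k-o(k)}$ points. For large $k$, the set $G_k$ is
covered by at most $\lambda^{-(1-\sigma/2)k}$ intervals of length
$\lambda^k$.

\emph{A uniform estimate.} Take $M,\delta$ from
Proposition~\ref{prop:thin} for $\varepsilon=\sigma/2$. Given a large $n$,
put $k=\lfloor n/(M+1)\rfloor$ and $t=n-k$. By self-similarity,
\[
\psi_n(x)=\lambda^{-t}\,\EE\,\psi_k\bigl(\lambda^{-t}(x-S_t)\bigr).
\]
Using \eqref{eq:frostman} and Proposition~\ref{prop:thin}, we find for
every $x$
\begin{align*}
|\psi_n(x)|
&\leq\lambda^{-t}\lambda^{\sigma k/3}\,\PP(S_t\in x-\lambda^t[0,2])
+\lambda^{-t}\|\psi_k\|_\infty\,\PP(S_t\in x-\lambda^tG_k)\\
&\leq\lambda^{\sigma k/3-o(n)}+\lambda^{\delta t-o(n)} .
\end{align*}
So $\|\psi_n\|_\infty\leq C\lambda^{\gamma n}$ for some $\gamma>0$, and
$\nu*\varphi_0+\sum_n\psi_n$ converges uniformly to a density of $\nu$.
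Since
$|\psi_n(x)-\psi_n(y)|\leq C\min\{\lambda^{\gamma n},\lambda^{-2n}|x-y|\}$,
this density is H\"older with exponent $\gamma/(2+\gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BC}]
By the theorem of Erd\H os and Kahane \cite[Proposition~2.3]{Sh14}, power
Fourier decay holds outside a zero-dimensional set of $\lambda$. It remains
to recall why the same is true of \eqref{eq:ES}; compare~\cite{Ho}.

Let $\lambda\in[1/2,b]$ with $b<1$, and let $P\neq0$ be a polynomial of
degree less than $n$ with coefficients in $\{0,\pm1\}$. By Jensen's
formula, $P$ has at most $k=k(b)$ nonzero roots in $|z|\leq(1+b)/2$.
Factoring $P$ gives
\[
|P(\lambda)|\geq\Bigl(\frac{1-b}2\Bigr)^n
\min\{1,\dist(\lambda,P^{-1}(0))\}^k .
\]
If \eqref{eq:ES} fails, then for every $\rho>0$ and infinitely many $n$ the
number $\lambda$ is within $\rho^n$ of one of at most $n3^n$ roots. Such
numbers form a set of dimension zero.
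\end{proof}

\section{Lines and curves through a Cantor dust}\label{sec:curves}

We now prove Theorems~\ref{thm:lines} and~\ref{thm:curves}. Sections over
the zero set of the density branch subexponentially. Sections over its
positivity set branch at the full rate, and almost all of this branching
survives when the line is bent.

Normalize $\cD\subset[0,1-\lambda]^2$, so that $K\subset[0,1]^2$. For
$w\in\cD^n$ put $(x_w,y_w)=\sum_{i<n}w_i\lambda^i$ and
$K_w=(x_w,y_w)+\lambda^nK$. The measure $P_r\mu$ is self-similar with
digits $P_r\cD$ and weights $1/N<\lambda$. Let $\cE$ be the set of slopes
$r$ for which exponential separation of the words in $\cD^n$, or power
Fourier decay, fails.

\subsection{Projections and sections}

We need the classical counting argument of Erd\H os and Kahane. Write
$\|\cdot\|$ for the distance to the nearest integer.

\begin{lemma}\label{lem:EK}
In a bounded interval, the numbers $\xi$ with
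$\|\xi\lambda^{-i}\|\geq\lambda/4$ for at most $W$ indices $i\in[1,n]$ are
covered by $C^{W+1}\sum_{k\leq W}\binom nk$ intervals of length
$\lambda^n$. The constant $C$ depends on the interval and is locally
uniform in $\lambda$.
\end{lemma}

\begin{proof}
Fix the exceptional indices, and let $k_i$ be an integer nearest to
$\xi\lambda^{-i}$. Given $k_i$, there are boundedly many possibilities for
$k_{i+1}$. There is only one if neither $i$ nor $i+1$ is exceptional, since
then $|k_{i+1}-k_i/\lambda|<1/2$. Finally, $k_n$ places $\xi$ in an
interval of length $\lambda^n$.
\end{proof}

The following lemma is essentially contained in \cite{Ho,SS}.

\begin{lemma}\label{lem:exceptional}
The set $\cE$ has Hausdorff dimension zero.
\end{lemma}

\begin{proof}
Distinct points $(x_w,y_w)$ of level $n$ are at least $c\lambda^n$ apart.
Let $\rho<\lambda$. In a bounded range, the slopes for which two of them
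project within $\rho^n$ of each other lie, for large $n$, in $N^{2n}$
intervals of length $O((\rho/\lambda)^n)$. If \eqref{eq:ES} fails, this
happens infinitely often for every $\rho$. These slopes have dimension
zero.

Since $s>1$, there are non-collinear $a_0,a_1,a_2\in\cD$. Put
$d_j=P_r(a_j-a_0)$, so that $d_2/d_1$ is a nonconstant M\"obius function of
$r$. Restrict $r$ to a compact set on which $d_1\neq0$. For
$\xi\in[1,1/\lambda]$, each $i\in[1,n]$ with
$\max_{j=1,2}\|\xi d_j\lambda^{-i}\|\geq\lambda/4$ contributes a factor of
modulus at most $1-c$ to $\widehat{P_r\mu}(\xi\lambda^{-n})$. If power
decay fails, then for every $\delta>0$ and infinitely many $n$ some $\xi$
has at most $\delta n$ such indices. Apply Lemma~\ref{lem:EK} to $\xi d_1$
and $\xi d_2$. It places $d_2/d_1$ in one of $O(e^{\varepsilon n})$ fixed
intervals of length $O(\lambda^n)$, where $\varepsilon\to0$ as
$\delta\to0$. These slopes also have dimension zero.
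\end{proof}

Fix $r\notin\cE$, and let $f=f_r$ be the H\"older density given by
Theorem~\ref{thm:criterion}. Its support is $A=P_rK$. For $w\in\cD^n$ write
$\pi w=y_w-rx_w$ and $T_wu=\lambda^{-n}(u-\pi w)$. By self-similarity and
continuity,
\begin{equation}\label{eq:refine}
f(u)=(N\lambda)^{-n}\sum_{w\in\cD^n}f(T_wu)\qquad\text{for every }u .
\end{equation}
A cylinder with $\dist(T_wu,A)\leq1$ has mass $N^{-n}$ and projects within
$O(\lambda^n)$ of $u$. Since $f$ is bounded,
\begin{equation}\label{eq:count}
\#\{w\in\cD^n:\dist(T_wu,A)\leq1\}\leq C(N\lambda)^n=C\lambda^{-(s-1)n}.
\end{equation}

\begin{lemma}\label{lem:zero}
Let $Z=\{u\in A:f(u)=0\}$. Then
$\max_{u\in Z}\#\{w\in\cD^n:T_wu\in A\}\leq\lambda^{-o(n)}$.
\end{lemma}

\begin{proof}
Let $V\subset A$ be an interval on which $f>0$. By \eqref{eq:refine}, $f$
is positive on $\pi w+\lambda^nV$ for every $w\in\cD^n$. So the compact set
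$Z$ is porous, and $\dimH Z<1$. Also, if $u\in Z$ and $T_wu\in A$, then
$T_wu\in Z$.

Suppose that for some $\kappa>0$ and infinitely many $n$ there is
$u_n\in Z$ with at least $\lambda^{-\kappa n}$ such words. Extend each of
them to an infinite word with projection $u_n$, and let $w$ be uniformly
distributed on these extensions. Let $\rho$ be a weak limit of the averages
of the laws of the first $n$ shifts of $w$. Then $\rho$ is shift invariant
and $\pi\rho$ is supported on $Z$.

For a word $\omega$ put
$q_l(\omega)=\lfloor\lambda^{-l}\pi(\omega_{<l})\rfloor$. Given $w_{<i}$,
the variable $q_l(w_{[i,i+l)})$ takes boundedly many values. Hence
\[
\kappa ln\leq\sum_{i<n}H(w_{[i,i+l)}\mid w_{<i})+O(l^2)
\leq\sum_{i<n}H\bigl(w_{[i,i+l)}\mid q_l(w_{[i,i+l)})\bigr)+O(n+l^2).
\]
Conditional entropy is concave in the joint law, so in the limit
\begin{equation}\label{eq:fibre-entropy}
\kappa l\leq H_\rho(\omega_{<l})-H_\rho(q_l)+O(1).
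\end{equation}
Jordan and Rapaport~\cite{JR} proved that, under exponential separation,
an ergodic measure $\rho'$ of entropy $h(\rho')$ satisfies
$\dim\pi\rho'=\min\{1,h(\rho')\}$. Almost every ergodic component $\rho'$
of $\rho$ projects into $Z$, so $\dim\pi\rho'=h(\rho')$. Concavity and
Fatou's lemma give $\liminf_lH_\rho(q_l)/l\geq h(\rho)$. Dividing
\eqref{eq:fibre-entropy} by $l$ now yields $\kappa\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Only the assertions about sections remain. If $f(u)=0$, use
Lemma~\ref{lem:zero}. If $f(u)>0$, then by \eqref{eq:refine} the weights
\begin{equation}\label{eq:theta}
\theta_u(w)=(N\lambda)^{-n}f(T_wu)/f(u),\qquad w\in\cD^n,
\end{equation}
define a probability measure on $K\cap P_r^{-1}(u)$. Cylinders of level $n$
have mass $O(\lambda^{(s-1)n})$, so the section has positive
$\mathcal H^{s-1}$-measure. This measure is finite by \eqref{eq:count}.
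\end{proof}

\subsection{Curves}

For a function $g$ and $w\in\cD^n$, define the magnification
\[
g_w(x)=\lambda^{-n}\bigl(g(x_w+\lambda^nx)-y_w\bigr),\qquad x\in[0,1].
\]
If $|g'-r|\leq\eta$ on $[0,1]$, then $|g_w'-r|\leq\eta$ and
\begin{equation}\label{eq:bend}
|g_w(0)-T_wg(0)|\leq\eta\lambda^{-n}.
\end{equation}
If in addition the graph of $g$ meets $K_w$, then
\begin{equation}\label{eq:meets}
\dist(g(0),A)\leq\eta,\qquad\dist(T_wg(0),A)\leq2\eta\lambda^{-n}.
\end{equation}
The next lemma produces a recurrent set in the sense of~\cite{MY}. The
strict returns in~\cite{JLX} have two branches; here we obtain almost the
maximal number.

\begin{lemma}\label{lem:returns}
Let $r\notin\cE$, $0<2c<\max f_r$ and $0<\varepsilon<s-1$. There is
$\eta>0$ such that the graph of every $g\in C^1[0,1]$ with
\begin{equation}\label{eq:class}
\max|g'-r|<\eta,\qquad f_r(g(0))>c
\end{equation}
meets $K$ in dimension at least $s-1-\varepsilon$. If $K=C_\lambda^2$,
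these graphs also meet $C_{\lambda'}^2$ in positive dimension for all
$\lambda'$ in a fixed neighbourhood of $\lambda$.
\end{lemma}

\begin{proof}
Choose $j$ and $\omega\in\cD^j$ with $f>2c$ on $\pi\omega+\lambda^jA$. For
any sequence of levels $u$ with $f(u)>c$, the laws \eqref{eq:theta} satisfy
the hypotheses of Lemma~\ref{lem:fibre}, so they are locally Bernoulli.
Consequently, for all large $n$ and every such $u$, some $j$-block
$[t,t+j)\subset[n/2,n)$ equals $\omega$ with $\theta_u$-probability at
least $N^{-j}/2$. On this event $f(T_{w_{<t}}u)>2c$. Each prefix of length
$t$ has probability at most $\lambda^{(s-1)t}\max f/c$. We may therefore
fix $n$ so large that, whenever $f(u)>c$, there is $t\in[n/2,n]$ with
\[
\#\{w\in\cD^t:f(T_wu)>2c\}\geq\lambda^{-(s-1-\varepsilon)t}.
\]

Choose $\eta$ so that $f$ varies by less than $c$ over distances
$2\eta\lambda^{-n}$. By \eqref{eq:bend}, every $g$ satisfying
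\eqref{eq:class} has, for some $t\in[n/2,n]$, at least
$\lambda^{-(s-1-\varepsilon)t}$ magnifications of depth $t$ that satisfy
\eqref{eq:class}. Iterate, dividing mass equally at each step. Every
selected word has $g_w(0)\in A$, so $g(x_w)-y_w=O(\lambda^{|w|})$ and the
limit measure lies on the graph. It gives mass at most
$\lambda^{(l-n)(s-1-\varepsilon)}$ to each cylinder of level $l$. The mass
distribution principle proves the first assertion.

For $\lambda'$ close to $\lambda$, the magnifications for $C_{\lambda'}^2$
by words of length at most $n$ have their levels within
$2\eta\lambda^{-n}$ of $T_wg(0)$. The same construction therefore applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Apart from countably many points, $\Gamma$ is a countable union of graphs.
So let $\Gamma$ be the graph of $g$ over an open interval, with $g''\neq0$.
Since $g'$ is locally bi-Lipschitz, the points with $g'(x)\in\cE$ form a
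set of dimension zero.

Let $r=g'(x_0)\notin\cE$ and fix $n$. Sufficiently near $x_0$,
\eqref{eq:count} and \eqref{eq:meets} show that each small cylinder has at
most $C\lambda^{-(s-1)n}$ descendants, $n$ levels down, that meet $\Gamma$.
Thus $K\cap\Gamma$ has dimension at most $s-1+O_r(1/n)$ near $x_0$. Taking
$n$ large and using a countable cover gives $\dimH(K\cap\Gamma)\leq s-1$.
This is the upper bound argument of~\cite{JLX}.

Now suppose that $0<\varepsilon<\dimH(K\cap\Gamma)$. By countable covering
again, there is $x_0$ with $r=g'(x_0)\notin\cE$ such that $K\cap\Gamma$ has
dimension greater than $\varepsilon$ over every neighbourhood of $x_0$. Fix
$n$ for which the maximum in Lemma~\ref{lem:zero} is at most
$\lambda^{-\varepsilon n}$. By compactness, for all small $c>0$,
\begin{equation}\label{eq:near-zero}
\dist(u,A)\leq c,\quad f(u)\leq c\quad\Longrightarrow\quad
\#\{w\in\cD^n:\dist(T_wu,A)\leq c\}\leq\lambda^{-\varepsilon n}.
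\end{equation}
Fix such a $c$, and take $\eta<c\lambda^n/2$ as in
Lemma~\ref{lem:returns}. Choose a small cylinder near $x_0$ on whose
horizontal range $|g'-r|<\eta$, and in which $K\cap\Gamma$ has dimension
greater than $\varepsilon$.

Suppose that $f(g_w(0))\leq c$ for every subcylinder $K_w$ meeting
$\Gamma$. By \eqref{eq:meets} and \eqref{eq:near-zero}, each of them would
have at most $\lambda^{-\varepsilon n}$ descendants, $n$ levels down, that
meet $\Gamma$. The dimension would then be at most $\varepsilon$. Hence
some $g_w$ satisfies \eqref{eq:class}, and
$\dimH(K\cap\Gamma)\geq s-1-\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

\section{The phase diagram of
\texorpdfstring{$x^\alpha+y^\alpha=1$}{the power equation}}
\label{sec:diagram}

In this section $K=C_\lambda^2$ with $1/4<\lambda<1/2$, so that
$s-1=d(\lambda)$. By Theorem~\ref{thm:curves}, it remains to decide when
$E_{\alpha,\lambda}$ has positive dimension. We use the models near the
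point $(0,1)$ introduced in~\cite{JLX}.

Give $C^1(0,1)$ the topology of locally uniform $C^1$ convergence. Call a
pair $(g,\lambda)$ \emph{stable} if, for all pairs $(\tilde g,\lambda')$ in
a neighbourhood of it, the graph of $\tilde g$ meets $C_{\lambda'}^2$ in
positive dimension. Stable pairs form an open set. By
Lemma~\ref{lem:returns}, a pair is stable as soon as one of its
magnifications satisfies \eqref{eq:class}.

\begin{lemma}\label{lem:multiple}
Let $G\in C^1(0,1)$ satisfy $G>0$ and $G'>0$, and let $1/4<\lambda<1/2$.
Then $(aG,\lambda)$ is stable for some $a>0$.
\end{lemma}

\begin{proof}
Fix $x_0\in C_\lambda\cap(0,1)$. Since $\dimH C_\lambda>0$, there is a
positive $y_0\in C_\lambda$ with $r=y_0G'(x_0)/G(x_0)\notin\cE$. Let $f_r$
attain its maximum at $b$. For a deep cylinder $K_w$ containing
$(x_0,y_0)$, put $a=(y_w+\lambda^{|w|}b)/G(x_w)$. Then $(aG)_w(0)=b$, and
$(aG)_w'\to r$ uniformly as $|w|\to\infty$. So \eqref{eq:class} eventually
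holds, with $c=f_r(b)/3$.
\end{proof}

The substitution $(x,y)=(\lambda^ku,1-\lambda^mv)$ maps $C_\lambda^2$ into
itself, and turns $x^\alpha+y^\alpha=1$ into
\[
v=\lambda^{-m}\bigl(1-(1-\lambda^{k\alpha}u^\alpha)^{1/\alpha}\bigr).
\]
If $k,m\to\infty$ and $k\alpha-m\to\kappa$, the right side converges in
$C^1(0,1)$ to $\alpha^{-1}\lambda^\kappa u^\alpha$. The set
$\mathcal P(\alpha)$ of possible limits $\kappa$ is $\mathbb R$ if $\alpha$
is irrational, and $q^{-1}\mathbb Z$ if $\alpha$ has reduced denominator
$q$. We may further substitute $u=u_0+\lambda^nx$, where $u_0$ is the left
endpoint of a level-$n$ interval of $C_\lambda$. Thus
$\dimH E_{\alpha,\lambda}>0$ whenever the function
\begin{equation}\label{eq:model}
x\longmapsto\alpha^{-1}\lambda^\kappa(u_0+\lambda^nx)^\alpha
\end{equation}
forms a stable pair with $\lambda$, for some $\kappa\in\mathcal P(\alpha)$,
$n\geq0$ and such $u_0$.

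\begin{proof}[Proof of Theorem~\ref{thm:diagram}]
For (1), apply Theorem~\ref{thm:curves} to $g(x)=(1-x^\alpha)^{1/\alpha}$
on $(0,1)$. Its proof shows that, when the dimension is positive, some
$g_w$ satisfies \eqref{eq:class}. Then $(g,\lambda)$ is stable, which gives
openness.

For (2), apply Lemma~\ref{lem:multiple} to $G(x)=x^\alpha$. Since
$\mathcal P(\alpha)=\mathbb R$, the function $aG$ has the form
\eqref{eq:model} with $n=0$ and $u_0=0$.

Suppose that (3) fails. Then there are distinct exponents $\alpha_i$ and
parameters $\lambda_i\to\lambda_*\in\Lambda$ with
$\dimH E_{\alpha_i,\lambda_i}=0$. By (2) the $\alpha_i$ are rational. We
may assume that $\alpha_i\to\alpha_*\in[1,\infty]$.

\emph{Bounded exponents.} If $\alpha_*<\infty$, the denominators of the
$\alpha_i$ tend to infinity. Choose $a$ so that
$(ax^{\alpha_*},\lambda_*)$ is stable, and then
$\kappa_i\in\mathcal P(\alpha_i)$ with
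$\alpha_i^{-1}\lambda_i^{\kappa_i}\to a$. The corresponding models with
$n=0$ converge to $ax^{\alpha_*}$. They are therefore stable for large $i$,
a contradiction.

\emph{Unbounded exponents.} Let $\alpha_*=\infty$, and suppress the index
$i$. Write $\alpha=t\lambda^{-n}$ with $1\leq t<1/\lambda$, and assume that
$t\to t_*$. Choose $a$ so that $(ae^{t_*x},\lambda_*)$ is stable. The model
\eqref{eq:model} equals
\[
\alpha^{-1}\lambda^\kappa u_0^\alpha
\Bigl(1+\frac{tx}{\alpha u_0}\Bigr)^\alpha .
\]
It converges to $ae^{t_*x}$ provided that $u_0\to1$ and
$\alpha^{-1}\lambda^\kappa u_0^\alpha\to a$. Every integer $\kappa$ is
allowed. So it suffices to show that the numbers
$\alpha\ln u_0/\ln(1/\lambda)$ become dense modulo one, for suitable sets
of endpoints $u_0$ tending to $1$.

Put $l=\lfloor n/3\rfloor$. Let $z\in[1-\lambda^b,1]$ be a left endpoint of
level $l$, where $b\geq1$ is fixed, and consider
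$u_0=z+(1-\lambda)\sum_{j=1}^l\varepsilon_j\lambda^{n-j}$ with
$\varepsilon_j\in\{0,1\}$. Taylor's formula gives
\[
\frac{\alpha\ln u_0}{\ln(1/\lambda)}
=\frac{\alpha\ln z}{\ln(1/\lambda)}
+\xi_z\sum_{j=1}^l\varepsilon_j\lambda^{-j}+O(\lambda^{n-2l}),
\qquad\xi_z=\frac{t(1-\lambda)}{z\ln(1/\lambda)} .
\]
For fair independent $\varepsilon_j$, the $h$-th Fourier coefficient of the
middle term has modulus $\prod_{j\leq l}|\cos(\pi h\xi_z\lambda^{-j})|$.
There are $2^{l-b}$ choices of $z$, and the numbers $\xi_z$ are
$c\lambda^l$-separated. For fixed $h\neq0$ and $W$, Lemma~\ref{lem:EK}
shows that the product is at most $\cos(\pi/16)^W$ for all but
$O_{h,W}(l^W)$ of them. A diagonal choice over $b$, $h$ and $W$ gives
$z\to1$ along which every nonzero Fourier coefficient tends to zero. The
phases then equidistribute modulo one. So some model is stable for large
$i$, a contradiction.
\end{proof}

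Two questions remain. On a line of rational exponent the zero phase can
extend above $1/4$, as shown in~\cite{JKLW,JLX} for $\alpha=2$, and we do
not determine its exact shape. Also, Theorem~\ref{thm:criterion} reduces
H\"older continuity at a given separated parameter, such as the Bernoulli
convolution with $\lambda=3/5$, to power Fourier decay, but it does not
establish that decay.

\end{document}
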